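\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{corB}{Corollary~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem*{thmD}{Theorem~D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\id}{id}

\title[Degree growth of groups of rational maps]{Degree growth of groups of rational maps\\ and the nilpotency class of zero entropy groups}
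\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a finitely generated semigroup of dominant rational maps in dimension $d$, all of whose elements have first dynamical degree $1$. We show that words of length $n$ have $k$-th degree $O(n^{2k(d-k)})$, which is optimal. We deduce the conjecture of Dinh, Lin, Oguiso and Zhang that a zero entropy group of automorphisms of a compact K\"ahler manifold has essential nilpotency class at most $d-1$. The proofs treat ratios of mixed intersection numbers as singular values, and also give a Berger--Wang formula for rational maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible projective variety over an algebraically closed field, or a connected compact K\"ahler manifold, of dimension $d\ge2$. In the second case ``rational'' will mean meromorphic. Fix an ample, respectively K\"ahler, class $L$. A dominant rational map $f:X\dashrightarrow X$ has \emph{degrees} $\deg_k(f):=(f^*L)^k\cdot L^{d-k}$, computed on a resolution of $f$, and \emph{dynamical degrees} $\lambda_k(f):=\lim_n\deg_k(f^n)^{1/n}$, see~\cite{DS,Tr,Da}. For a finite non-empty set $S$ of such maps, write $S^n$ for the set of compositions of $n$ elements of $S$. Our aim is to control the degrees on $S^n$ in terms of the dynamical degrees of individual elements.

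Much is now known when $S$ consists of a single map. Precise asymptotics for $\deg_1(f^n)$ under the condition $\lambda_1^2>\lambda_2$ are given in~\cite{BFJ,DF}, and recursive inequalities for all $k$ in~\cite{X}. Dinh, Lin, Oguiso and Zhang~\cite{DLOZ} proved that $\deg_1(f^n)=O(n^{2(d-1)})$ for automorphisms of zero entropy. Very recently Hu~\cite{Hu}, building on his work with Jiang on endomorphisms~\cite{HJ}, bounded $\deg_k(f^n)/\lambda_k^n$ by a polynomial for arbitrary $f$ and $k$. These results do not control words in several generators, because the constants depend on the map being iterated. For birational maps of surfaces one can use the isometric action on a hyperbolic space~\cite{Ca}, but this tool is specific to dimension two.

\begin{thmA}
Let $S$ be a finite set of dominant rational self-maps of $X$. Assume that $\lambda_1(g)=1$ for every $g$ in the semigroup generated by $S$. Then there is a constant $C>0$ such that
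\begin{equation}\label{eq:main}
\deg_k(g)\le C\,n^{2k(d-k)}
\end{equation}
for all $n\ge1$, $g\in S^n$ and $0\le k\le d$.
\end{thmA}

Taking $S$ symmetric, we obtain a statement about finitely generated groups of birational maps, such as subgroups of the Cremona group of any rank. The exponent is optimal for all $k$ and $d$, see Example~\ref{eg:sharp}. We claim no novelty in the case of one generator.

Suppose that $X$ is a compact K\"ahler manifold. A group $G\subset\Aut(X)$ has \emph{zero entropy} if all its elements have zero topological entropy. Such a group has a finite index subgroup acting unipotently on $H^2(X,\R)$. The derived length and the nilpotency class of the resulting unipotent group are called the \emph{essential} derived length and nilpotency class of $G$. It is shown in~\cite{DLOZ} that the former is at most $d-1$, and it is conjectured there that the same bound holds for the latter. Theorem~A implies this conjecture, and its proof gives a refinement involving the Kodaira dimension $\kappa(X)$.

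\begin{corB}
Let $X$ be a compact K\"ahler manifold and let $G\subset\Aut(X)$ have zero entropy. Then $G$ has a finite index subgroup whose image in $\GL(H^2(X,\R))$ is unipotent. For any such subgroup, the image is nilpotent of class at most $d-\max\{\kappa(X),1\}$.
\end{corB}

The argument is not tied to characteristic zero.

\begin{corC}
Let $X$ be a projective variety over an algebraically closed field, and let $G\subset\Aut(X)$ satisfy $\lambda_1(g)=1$ for all $g\in G$. Then a finite index subgroup of $G$ acts on $N^1(X)_\R$ through a unipotent group of nilpotency class at most $d-1$.
\end{corC}

It is not even clear from the hypothesis of Theorem~A that the degrees on $S^n$ grow subexponentially. This is part of our last result, which holds for any $S$. Define the \emph{joint dynamical degree}
$$
\Lambda(S):=\lim_{n\to\infty}\,\max_{g\in S^n}\,\deg_1(g)^{1/n}.
$$

\begin{thmD}
Let $S$ be a finite set of dominant rational self-maps of $X$. Then
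\begin{equation}\label{eq:BW}
\Lambda(S)=\sup_{n\ge1}\,\max_{g\in S^n}\,\lambda_1(g)^{1/n}.
\end{equation}
Moreover, there are constants $C,a>0$ such that for all $n\ge1$,
\begin{equation}\label{eq:twosided}
C^{-1}\Lambda(S)^n\le\max_{g\in S^n}\deg_1(g)\le C\,n^a\Lambda(S)^n.
\end{equation}
\end{thmD}

Thus a finitely generated group of birational maps either contains an element with $\lambda_1>1$ or satisfies~\eqref{eq:main}. For matrices, \eqref{eq:BW} is the theorem of Berger and Wang~\cite{BW}. Its version for isometries of hyperbolic spaces, see~\cite{BF}, covers birational maps of surfaces. We do not treat the analogue of~\eqref{eq:BW} for the higher dynamical degrees.

\smallskip

Our starting point is the work of Favre and Wulcan on monomial maps~\cite{FW}, see also~\cite{Lin}. They write the $k$-th degree of the map defined by a matrix $A^n$ as a mixed volume of two convex bodies, and compare it with $\|\wedge^kA^n\|$. In other words, ratios of consecutive mixed volumes are singular values, up to constants. Their proofs use two further ideas: the reference body may be replaced by one that is adapted to the problem, and a body with a large gap in its singular values is almost flat, so that its mixed volumes almost factor.

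A general rational map has no matrix. We read the dictionary backwards, and \emph{define} the singular values of two nef classes on birational models of $X$ as ratios of their mixed intersection numbers. Although these classes span an infinite dimensional space, they then behave in many respects like ellipsoids in $\R^d$. This lets us transplant arguments of Rota--Strang~\cite{RS}, Bochi~\cite{Bo} and Levitzki (see~\cite{RR}) on sets of matrices, and leads to Theorem~D.

For Theorem~A, the adapted class $M$ is the convex combination of largest volume of the classes $g^*L$, where $g$ has length at most $n$. Suppose that two consecutive singular values of $L$ with respect to $M$ have a small ratio $\eta^2$. Then $L$ is almost flat, and by the Hodge index theorem each generator tilts the corresponding flat by $O(\eta)$. The classes $g^*L$ average to $M$, so they cannot all lie near one flat. Hence $n\eta$ is bounded from below, which gives~\eqref{eq:main}. The use of Siu's inequality to estimate degrees is due to Dang~\cite{Da}, and Hodge index estimates close to~\eqref{eq:tilt} below are central to~\cite{HJ,Hu}.

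\smallskip

Section~\ref{sec:classes} recalls the intersection theory we need, and Section~\ref{sec:sing} introduces singular values. Joint dynamical degrees are discussed in Section~\ref{sec:joint}. Theorems~A and~D are proved in Sections~\ref{sec:pfA} and~\ref{sec:pfD}, and the two corollaries in Section~\ref{sec:zero}.

\section{Classes on birational models}\label{sec:classes}

\subsection{The inductive limit}
In the projective case, a \emph{model} is a birational morphism $Y\to X$ from a projective variety, and $N(Y):=N^1(Y)_\R$ is the space of real Cartier divisors modulo numerical equivalence. In the K\"ahler case, a model is a modification $Y\to X$ with $Y$ a compact K\"ahler manifold, and $N(Y):=H^{1,1}(Y,\R)$. Following~\cite{BFJ,DF}, we set
$$
\cN:=\varinjlim_Y N(Y).
$$
The intersection number of $d$ classes is well defined on $\cN$, and so are the notions of nef and pseudo-effective class. We write $A\le B$ if $B-A$ is pseudo-effective. This condition is closed on each $N(Y)$, and nef classes are $\ge0$. Let $\cP$ be the convex cone of nef classes $A$ with $A^d>0$.

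A dominant rational map $g$ induces a linear map $g^*:\cN\to\cN$, and $(g\circ h)^*=h^*g^*$. The map $g^*$ preserves nefness, the cone $\cP$ and the relation $\le$. It multiplies intersection numbers by the topological degree of $g$, that is, by the degree of a resolution of $g$.

\subsection{Positivity}
We use three known facts.
\begin{itemize}
\item[(P1)] Intersection numbers of nef classes are non-negative, and non-decreasing in each argument with respect to $\le$. They are positive on $\cP$.
\item[(P2)] \emph{Siu's inequality.} If $A$ is nef and $M\in\cP$, then
$$A\le d\,\frac{A\cdot M^{d-1}}{M^d}\,M.$$
\item[(P3)] \emph{Hodge index theorem.} Let $\Omega$ be a product of $d-2$ nef classes, and set $q(x,y):=x\cdot y\cdot\Omega$. If $q(M,M)>0$, then $q$ is negative semi-definite on the $q$-orthogonal complement of $M$.
\end{itemize}
For the projective case see~\cite[Sect.~1.6 and Thm.~2.2.15]{La}, and~\cite{Cu} in arbitrary characteristic. In the K\"ahler case (P2) is a theorem of Popovici~\cite{Po}, and (P3) follows from~\cite{DN} by approximating nef classes by K\"ahler classes.

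\subsection{Three inequalities}

\begin{lem}\label{lem:hodge}
Let $q$ be as in {\rm(P3)}, and let $x,y,A,M$ be nef classes with $q(M,M)>0$. Then
\begin{align}
q(x,x)\,q(M,M)&\le q(x,M)^2,\label{eq:KT}\\
q(x,y)\,q(M,M)&\le 2\,q(x,M)\,q(y,M).\label{eq:two}
\end{align}
If $q(x,M)$ and $q(y,M)$ are positive, then also
\begin{equation}\label{eq:tilt}
\left(\frac{q(x,A)}{q(x,M)}-\frac{q(y,A)}{q(y,M)}\right)^2\le
\frac{2\,q(x,y)}{q(x,M)\,q(y,M)}\cdot\frac{q(A,M)^2}{q(M,M)}.
\end{equation}
\end{lem}

\begin{proof}
For a nef class $z$, let $z':=z-\frac{q(z,M)}{q(M,M)}M$. By (P3) and (P1),
\begin{equation}\label{eq:proj}
0\le-q(z',z')=\frac{q(z,M)^2}{q(M,M)}-q(z,z)\le\frac{q(z,M)^2}{q(M,M)}.
\end{equation}
This contains~\eqref{eq:KT}. Next, $q(x,y)=q(x,M)q(y,M)/q(M,M)+q(x',y')$. By Cauchy--Schwarz and~\eqref{eq:proj} the second term is at most the first, whence~\eqref{eq:two}.

Finally, the class $D:=x/q(x,M)-y/q(y,M)$ is orthogonal to $M$. Thus the left hand side of~\eqref{eq:tilt} equals $q(D,A')^2$, which is at most $q(D,D)\,q(A',A')$. Since $q(x,x),q(y,y)\ge0$, we have $-q(D,D)\le2q(x,y)/(q(x,M)q(y,M))$. We conclude by~\eqref{eq:proj} applied to $A$.
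\end{proof}

\section{Mixed volumes and singular values}\label{sec:sing}

\subsection{Definition}
Given $A,M\in\cP$, the \emph{singular values of $A$ with respect to $M$} are
$$
\sigma_k(A,M):=\frac{A^k\cdot M^{d-k}}{A^{k-1}\cdot M^{d-k+1}},\qquad 1\le k\le d.
$$
Their product is $A^d/M^d$, and $\sigma_1\ge\dots\ge\sigma_d>0$ by~\eqref{eq:KT}. Applying (P2) in both directions, we get
\begin{equation}\label{eq:sandwich}
d^{-1}\sigma_d(A,M)\,M\le A\le d\,\sigma_1(A,M)\,M.
\end{equation}
In particular, any class in $\cP$ is dominated by a multiple of any other. Since $\sigma_1^{d-1}\sigma_d\ge A^d/M^d$, we also have
\begin{equation}\label{eq:reverse}
M\le d\,\sigma_1(A,M)^{d-1}\,\frac{M^d}{A^d}\,A.
\end{equation}

\subsection{Finite sets of classes}
The next lemma provides a substitute for the John ellipsoid.

\begin{lem}\label{lem:john}
Let $\cA\subset\cP$ be a finite non-empty set, and let $M$ maximize $M^d$ on the convex hull $\conv(\cA)$. Then $\sigma_1(A,M)\le1$ and $A\le dM$ for all $A\in\conv(\cA)$.
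\end{lem}

\begin{proof}
The derivative of $(M+t(A-M))^d$ at $t=0$ is non-positive, so $A\cdot M^{d-1}\le M^d$. Now use~\eqref{eq:sandwich}.
\end{proof}

The following replaces the linear dependence of $d+1$ vectors in $\R^d$.

\begin{lem}\label{lem:dep}
If $A_0,\dots,A_d\in\cP$, then $A_i\le d\sum_{l\ne i}A_l$ for some $i$.
\end{lem}

\begin{proof}
Let $M:=\sum_lA_l$. For some $i$ we have $A_i\cdot M^{d-1}\le M^d/(d+1)$, and so $(d+1)A_i\le dM$ by (P2). Subtract $dA_i$ from both sides.
\end{proof}

\section{Joint dynamical degrees}\label{sec:joint}

By an \emph{operator} we mean a map $T=t\,g^*$ on $\cN$, where $t>0$ and $g$ is a dominant rational self-map. For $M\in\cP$, let $\|T\|_M$ be the least $r$ such that $TM\le rM$. This quantity is submultiplicative. By (P1) and~\eqref{eq:sandwich},
\begin{equation}\label{eq:norm}
\sigma_1(TM,M)\le\|T\|_M\le d\,\sigma_1(TM,M).
\end{equation}
For a finite set $\cT$ of operators, put $\|\cT\|_M:=\max_{T\in\cT}\|T\|_M$ and
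$$
\rho(\cT):=\lim_n\|\cT^n\|_M^{1/n}=\inf_n\|\cT^n\|_M^{1/n},
$$
where $\cT^n$ is the set of products of $n$ elements of $\cT$. By~\eqref{eq:sandwich}, $\rho(\cT)$ does not depend on $M$. Comparing volumes gives $\|g^*\|_M\ge1$, so $\rho(\cT)>0$. Since $\sigma_1(g^*L,L)=\deg_1(g)/L^d$, we see from~\eqref{eq:norm} that $\rho(\{g^*\})=\lambda_1(g)$, and that $\Lambda(S)$ exists and equals $\rho(\{s^*:s\in S\})$.

\begin{lem}\label{lem:extremal}
For any $r>\rho(\cT)$ there is a class $M\in\cP$ with $\|\cT\|_M\le dr$.
\end{lem}

\begin{proof}
Choose $n\ge1$ with $\|\cT^n\|_L\le r^n$, and apply Lemma~\ref{lem:john} to
$$\cA:=\{r^{-i}TL:\ T\in\cT^i,\ 0\le i<n\}.$$
If $T\in\cT$ and $A\in\cA$, then $TA\le rA'$ for some $A'\in\cA$, and so $TA\le drM$. As $M\in\conv(\cA)$, it follows that $TM\le drM$.
\end{proof}

For matrices the next inequality is due to Bochi~\cite{Bo}. It will be important that the constant does not depend on $M$.

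\begin{prop}\label{prop:bochi}
There is a constant $c_d\ge1$, depending only on $d$, such that for any finite set $\cT$ of operators and any $M\in\cP$,
$$
\|\cT^d\|_M\le c_d\,\rho(\cT)\,\|\cT\|_M^{d-1}.
$$
\end{prop}

\begin{proof}
After scaling $\cT$ we may assume that $\|\cT\|_M=1$. By Lemma~\ref{lem:extremal} there is $B\in\cP$ with $\|\cT\|_B\le\delta:=2d\rho(\cT)$. Write $\sigma_k:=\sigma_k(B,M)$, and for $0\le j\le d-1$ consider the linear form
$$
a_j(A):=\frac{A\cdot B^j\cdot M^{d-j-1}}{B^j\cdot M^{d-j}}.
$$
Then $a_j(M)=1$ and $a_j(B)=\sigma_{j+1}$. If $A$ is nef and $j\le d-2$, then $a_{j+1}(A)\le2a_j(A)$, by~\eqref{eq:two} with $\Omega=B^j\cdot M^{d-j-2}$.

Let $1\le k\le d$ and $\epsilon\ge0$. Suppose that $A\in\cP$ satisfies $A\le M$ and, in case $k<d$, also $a_k(A)\le\epsilon$. We claim that
\begin{equation}\label{eq:split}
A\le d\,2^dF,\qquad\text{where }F:=\sigma_k^{-1}B+\epsilon M.
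\end{equation}
Indeed, $a_j(F)=\sigma_{j+1}/\sigma_k+\epsilon$. For $j<k$ we have $a_j(A)\le1\le a_j(F)$, and for $j\ge k$ we have $a_j(A)\le2^d\epsilon\le2^da_j(F)$. Since $F^{d-1}$ is a non-negative combination of the products $B^j\cdot M^{d-j-1}$, we get $A\cdot F^{d-1}\le2^dF^d$. The claim follows from (P2).

Applying $T\in\cT$ to~\eqref{eq:split} gives $TA\le d\,2^d(\delta\sigma_k^{-1}B+\epsilon M)$. Hence
$$
a_{k-1}(TA)\le d\,2^d(\delta+\epsilon),\qquad\text{and also}\qquad TA\le TM\le M.
$$
We start with $A=M$, $k=d$, $\epsilon=0$, and perform this step $d$ times. For each $T\in\cT^d$ we find that $a_0(TM)=\sigma_1(TM,M)$ is at most $\delta$ times a constant depending only on $d$. We conclude by~\eqref{eq:norm}.
\end{proof}

\section{Degree growth -- Proof of Theorem A}\label{sec:pfA}

In this section $\lesssim$ denotes an inequality up to a positive factor that is independent of $n$ and of the word $g$. We write $\asymp$ when it holds in both directions.

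Formula~\eqref{eq:BW} will be proved in Section~\ref{sec:pfD}, without using the present section. It shows that $\Lambda(S)=1$ under the assumption of Theorem~A. Theorem~A is therefore the case $e=d$ of the following result.

\begin{thm}\label{thm:weighted}
Assume that $\Lambda(S)=1$. Let $1\le e\le d$, and let $\Theta$ be a product of $d-e$ nef classes, each fixed by $s^*$ for all $s\in S$, such that $L^e\cdot\Theta>0$. Then for $0\le k\le e$, $n\ge1$ and $g\in S^n$,
$$
(g^*L)^k\cdot L^{e-k}\cdot\Theta\lesssim n^{2k(e-k)}.
$$
\end{thm}

The proof relies on a doubling property, which holds for an arbitrary $S$. Set
$$
\cT:=\{\id\}\cup\{\Lambda(S)^{-1}s^*:s\in S\},\qquad
\cC_n:=\conv\{TL:T\in\cT^n\}.
$$
Then $\rho(\cT)=1$, the sets $\cC_n\subset\cP$ increase with $n$, and $\cC_{n+m}=\conv(\cT^m\cC_n)$. Let $M_n\in\cC_n$ be a class of maximal volume, as in Lemma~\ref{lem:john}. For two sets of classes, we write $\cA\le\cB$ if each element of $\cA$ is dominated by some element of $\cB$.

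\begin{prop}\label{prop:doubling}
There is a constant $K>1$ such that $\cC_{2n}\le K\cC_n$ for all $n$.
\end{prop}

We postpone its proof to Section~\ref{sec:doubling}.

\subsection{Proof of Theorem~\ref{thm:weighted}}
By (P1), the topological degree of a map $g$ is at most $\|g^*\|_L^d$. Applied to the iterates of $s\in S$, this shows that $s$ has topological degree $1$. Thus $s^*$ preserves intersection numbers, and the cases $k=0$ and $k=e$ are trivial. Note also that the product of $\Theta$ with any $e$ classes in $\cP$ is positive, by~\eqref{eq:sandwich}.

Fix $n\ge1$, and write
$$M:=M_n,\qquad m_j:=L^j\cdot M^{e-j}\cdot\Theta,\qquad \tau_j:=m_j/m_{j-1}.$$
Let $g$ be a word of length at most $n$. Then $g^*L\le dM$. Moreover $g^*M\in\cC_{2n}$, so $g^*M\le dKM$ by Proposition~\ref{prop:doubling}. Since $g^*M$ and $M$ have the same volume, \eqref{eq:reverse} gives $M\le d(dK)^{d-1}g^*M$. Consequently, for $0\le j\le e$,
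\begin{equation}\label{eq:shape}
(g^*L)^j\cdot M^{e-j}\cdot\Theta\asymp(g^*L)^j\cdot(g^*M)^{e-j}\cdot\Theta=m_j.
\end{equation}

The main point is that the sequence $\tau_j$ has no large gaps.

\begin{lem}\label{lem:gap}
For $1\le k\le e-1$ we have $\tau_k\lesssim n^2\,\tau_{k+1}$.
\end{lem}

Granting this, set $F(i,j):=(g^*L)^i\cdot L^j\cdot M^{e-i-j}\cdot\Theta$. By~\eqref{eq:two},
$$
F(i+1,j+1)\,F(i,j)\le2\,F(i+1,j)\,F(i,j+1)\qquad\text{if }i+j\le e-2.
$$
Multiply these inequalities over $0\le i<k$ and $0\le j<e-k$. After cancellation, and using~\eqref{eq:shape}, we obtain
$$
F(k,e-k)\le2^{k(e-k)}\,\frac{F(k,0)\,F(0,e-k)}{F(0,0)}
\asymp\frac{m_k\,m_{e-k}}{m_0}
=m_e\prod_{i=1}^k\frac{\tau_i}{\tau_{e-k+i}}.
$$
Here $m_e=L^e\cdot\Theta$ is a constant, and each of the $k$ factors is $\lesssim n^{2(e-k)}$ by Lemma~\ref{lem:gap}. This proves Theorem~\ref{thm:weighted}.

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
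Define $\eta>0$ by $\eta^2=\tau_{k+1}/\tau_k=m_{k-1}m_{k+1}/m_k^2$. By~\eqref{eq:KT}, $\eta\le1$. We must show that $n\eta\gtrsim1$.

Take a word $g=s_t\circ\dots\circ s_1$ with $0\le t\le n$, and put $L_i:=(s_i\circ\dots\circ s_1)^*L$. Thus $L_0=L$ and $L_t=g^*L=:A$. There is a constant $b$ with $b^{-1}L\le s^*L\le bL$ for all $s\in S$. Pulling back by $s_i\circ\dots\circ s_1$, we get
\begin{equation}\label{eq:step}
b^{-1}L_i\le L_{i+1}\le bL_i.
\end{equation}
For a product $Z$ of $k$ classes in $\cP$, set
$$
\psi(Z):=\frac{Z\cdot A\cdot M^{e-k-1}\cdot\Theta}{Z\cdot M^{e-k}\cdot\Theta}.
$$
Since $L\le dM$ we have $\tau_k\le d$, and so by~\eqref{eq:shape},
\begin{equation}\label{eq:end}
\psi(L_t^k)\asymp\tau_{k+1}=\eta^2\tau_k\le d\,\eta.
\end{equation}

We pass from $L_i^k$ to $L_{i+1}^k$ by changing one factor at a time. The square of the resulting change in $\psi$ is the left hand side of~\eqref{eq:tilt}, with $x=L_i$, $y=L_{i+1}$ and
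$$
\Omega=L_i^{l}\cdot L_{i+1}^{k-1-l}\cdot M^{e-k-1}\cdot\Theta
$$
for some $0\le l\le k-1$. By~\eqref{eq:step} and~\eqref{eq:shape},
$$
q(x,y)\asymp m_{k+1},\qquad q(x,M)\asymp q(y,M)\asymp m_k,\qquad q(M,M)\asymp m_{k-1}.
$$
Also $q(A,M)\le d\,q(M,M)$, because $A\le dM$. Hence the right hand side of~\eqref{eq:tilt} is $\lesssim\eta^2$. Summing over the $kt\le dn$ changes and using~\eqref{eq:end}, we find $\psi(L^k)\lesssim n\eta$. That is,
$$
L^k\cdot g^*L\cdot M^{e-k-1}\cdot\Theta\lesssim n\eta\,m_k
$$
for every word $g$ of length at most $n$. The left hand side is linear in $g^*L$, and $M$ is a convex combination of these classes. We may therefore replace $g^*L$ by $M$, which yields $m_k\lesssim n\eta\,m_k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:doubling}}\label{sec:doubling}
Since $\cC_{t+1}=\conv(\cT\cC_t)$, an inequality $\cC_{t+m}\le R\,\cC_t$ remains true when $t$ is increased. By iteration,
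\begin{equation}\label{eq:persist}
\cC_{t+m}\le R\,\cC_t\quad\Longrightarrow\quad
\cC_{u+im}\le R^i\,\cC_u\ \text{ for all }u\ge t,\ i\ge1.
\end{equation}
Put $K_1:=d^2(2d)^d$, and choose $K_0\ge K_1^2$ such that $\cC_1\le K_0\,\cC_0$.

We first observe that there is an integer $N\ge1$ such that, for any finite set $\cU$ of operators and any $M\in\cP$,
\begin{equation}\label{eq:uniform}
\rho(\cU)=1\ \text{ and }\ \|\cU\|_M\le dK_0\quad\Longrightarrow\quad\|\cU^N\|_M\le2^N.
\end{equation}
Indeed, by Proposition~\ref{prop:bochi} the numbers $b_j:=\log\|\cU^{d^j}\|_M$ satisfy $b_{j+1}\le\log c_d+(d-1)b_j$. Thus $b_j\le(d-1)^j(\log(dK_0)+j\log c_d)$. This is at most $d^j\log2$ for some $j$ depending only on $d$ and $K_0$, and we take $N=d^j$.

Next we claim that
\begin{equation}\label{eq:induct}
\cC_{t+m}\le K_0\,\cC_t\quad\Longrightarrow\quad\cC_{t+Nm+2m}\le K_0\,\cC_{t+Nm}.
\end{equation}
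The assumption and Lemma~\ref{lem:john} give $\|\cT^m\|_{M_t}\le dK_0$. By~\eqref{eq:uniform}, $\|\cT^{Nm}\|_{M_t}\le2^N$. Every class in $\cC_t$ is at most $dM_t$, so every class in $\cC_{t+Nm}$ is at most $d\,2^NM_t$. In particular $M_{t+Nm}^d\le(2d)^{dN}M_t^d$. Hence there is $u=t+im$, with $0\le i<N$, such that
$$
M_{u+m}^d\le(2d)^dM_u^d.
$$
As $M_u\in\cC_{u+m}$, Lemma~\ref{lem:john} gives $\sigma_1(M_u,M_{u+m})\le1$. By~\eqref{eq:reverse}, $M_{u+m}\le d(2d)^dM_u$, and therefore $\cC_{u+m}\le K_1\cC_u$. Now~\eqref{eq:induct} follows from~\eqref{eq:persist}, since $K_1^2\le K_0$.

Starting from $(t,m)=(0,1)$, we deduce that $\cC_{t_j+2^j}\le K_0\,\cC_{t_j}$ for all $j\ge0$, where $t_j:=N(2^j-1)$. Given $n$, let $j$ be the largest integer with $t_j\le n$. Then $n<2N\cdot2^j$, and~\eqref{eq:persist} gives
$$
\cC_{2n}\subset\cC_{n+2N\cdot2^j}\le K_0^{2N}\cC_n.
$$
This proves the proposition.

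\section{Proof of Theorem D}\label{sec:pfD}

Write $\Lambda:=\Lambda(S)$. The lower bound in~\eqref{eq:twosided} follows from~\eqref{eq:norm}, because $\rho$ is an infimum. By Proposition~\ref{prop:doubling} we have $\cC_{2^j}\le K^j\cC_1$, which gives the upper bound with $a=\log_2K$.

To prove~\eqref{eq:BW} we use a form of Levitzki's theorem that a semigroup of nilpotent matrices is nilpotent. We need a version without linear structure, in which the dimension is replaced by a chain condition.

Let a semigroup $\Sigma$ act on the left on a set $P$ and on the right on a set $Q$. Let $\langle\cdot,\cdot\rangle:P\times Q\to\R$ be a function such that $\langle sp,\xi\rangle=\langle p,\xi s\rangle$ for all $s\in\Sigma$. A subset $I\subset\Sigma$ is \emph{nilpotent} if $\langle I^nP,Q\rangle=0$ for some $n$. A \emph{ladder} of length $m$ is a sequence of $m$ pairs $(p_i,\xi_i)\in P\times Q$ with
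$$
\langle p_i,\xi_i\rangle\ne0\ \text{ for all }i,\qquad\langle p_l,\xi_i\rangle=0\ \text{ for }l<i.
$$

\begin{lem}\label{lem:levitzki}
Assume that all ladders have length at most $r$, and that $\{s\}$ is nilpotent for each $s\in\Sigma$. Then $\langle\Sigma^rP,Q\rangle=0$.
\end{lem}

\subsection{Proof of formula~\eqref{eq:BW}}
Let $\mu$ be the right hand side of~\eqref{eq:BW}. Clearly $\mu\le\Lambda$. Assume for a contradiction that $\mu<\Lambda$. For $j\ge1$ set
$$
\cT_j:=\{(2d\Lambda^j)^{-1}g^*:\ g\in S^j\}.
$$
Then $\rho(\cT_j)=1/(2d)$, so Lemma~\ref{lem:extremal} provides $B_j\in\cP$ with $\|\cT_j\|_{B_j}\le1$. We define:
\begin{itemize}
\item $\Sigma$, the semigroup of sequences $(T_j)_j$ such that $T_j\in\cT_j^m$ for some $m\ge1$ independent of $j$;
\item $P$, the set of sequences $(p_j)_j$ in $\cP$ with $p_j\le B_j$;
\item $Q$, the set of sequences $(\xi_j)_j$ of linear forms on $\cN$ that are non-negative on pseudo-effective classes and satisfy $\xi_j(B_j)\le1$.
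\end{itemize}
The semigroup $\Sigma$ acts termwise, on $P$ by evaluation and on $Q$ by composition. Fix a non-principal ultrafilter $\omega$ on the positive integers, and set $\langle p,\xi\rangle:=\lim_\omega\xi_j(p_j)\in[0,1]$. Let us check the assumptions of Lemma~\ref{lem:levitzki} with $r=d$.

If $s=(T_j)\in\Sigma$, then $\|T_j\|_{B_j}\le1$ and $\rho(\{T_j\})\le(\mu/\Lambda)^j\to0$. By Proposition~\ref{prop:bochi}, $\|T_j^d\|_{B_j}\to0$. Thus $\langle s^dP,Q\rangle=0$.

Suppose that $(p^{(i)},\xi^{(i)})$, $0\le i\le d$, is a ladder of length $d+1$. Choose $\epsilon>0$ with $d^2\epsilon<\min_i\langle p^{(i)},\xi^{(i)}\rangle$. For each $j$, apply Lemma~\ref{lem:dep} to the classes $\epsilon^lp^{(l)}_j$, $0\le l\le d$. One and the same index $i$ works for $\omega$-almost all $j$. Pairing with $\xi^{(i)}$, we obtain
$$
\epsilon^i\langle p^{(i)},\xi^{(i)}\rangle\le d\sum_{l>i}\epsilon^l\le d^2\epsilon^{i+1},
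$$
contrary to the choice of $\epsilon$. So all ladders have length at most $d$.

Lemma~\ref{lem:levitzki} now gives $\langle\Sigma^dP,Q\rangle=0$. On the other hand, $\|\cT_j^d\|_{B_j}\ge\rho(\cT_j)^d=(2d)^{-d}$. By~\eqref{eq:norm} there is $T_j\in\cT_j^d$ with $\sigma_1(T_jB_j,B_j)\ge d^{-1}(2d)^{-d}$. Take $s=(T_j)\in\Sigma^d$, $p=(B_j)$ and $\xi_j(A)=(A\cdot B_j^{d-1})/B_j^d$. Then $\langle sp,\xi\rangle\ge d^{-1}(2d)^{-d}>0$. This contradiction proves~\eqref{eq:BW}.

\subsection{Proof of Lemma~\ref{lem:levitzki}}
It is enough to show that $\Sigma$ is nilpotent. Indeed, let $n$ be the least integer with $\langle\Sigma^nP,Q\rangle=0$, where $\Sigma^0P:=P$. If $n\ge1$, pick elements with $\langle s_1\cdots s_{n-1}p,\xi\rangle\ne0$. The pairs $(s_i\cdots s_{n-1}p,\ \xi s_1\cdots s_{i-1})$, $1\le i\le n$, form a ladder, and so $n\le r$.

We argue by induction on $r$, the case $r=0$ being trivial. For a subset $Y$ of $P$ or $Q$, let $Y^\perp$ consist of the elements of the other set that pair to zero with all of $Y$. For $Y\subset P$ write $\overline Y:=Y^{\perp\perp}$, and call $Y$ a \emph{flat} if $\overline Y=Y$. We have $s\overline Y\subset\overline{sY}$ for $s\in\Sigma$. The smallest flat is $O:=Q^\perp$, and it is $\Sigma$-invariant. A chain of flats $W_0\subsetneq\dots\subsetneq W_m$ gives a ladder of length $m$, on choosing $p_i\in W_i\setminus W_{i-1}$ and a suitable $\xi_i\in W_{i-1}^\perp$. Hence $m\le r$.

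We claim that
\begin{itemize}
\item[$(*)$] a subsemigroup $I\subset\Sigma$ that preserves a flat $W\ne O,P$ is nilpotent.
\end{itemize}
Since $W\ne P$, any ladder in $W\times Q$ can be extended at its end by a pair in $P\times W^\perp$. Since $W\ne O$, any ladder in $P\times W^\perp$ can be extended at its beginning by a pair in $W\times Q$. So the induction hypothesis applies to the actions of $I$ on $(W,Q)$ and on $(P,W^\perp)$. It gives $I^{r-1}W\subset O$ and $I^{r-1}P\subset W$, which proves $(*)$.

Assume now that $\Sigma$ is not nilpotent, and consider the flats $\overline{IP}$ with $I\subset\Sigma$ nilpotent. None of them equals $P$, for otherwise $\overline{I^nP}=P$ for all $n$, and then $P=O$. At least one of them differs from $O$, since $sP\not\subset O$ for some $s\in\Sigma$. Thus there is a maximal such flat $W$, and $W\ne O,P$.

Let $J:=\{s\in\Sigma:sP\subset W\}$. This subsemigroup preserves $W$ and satisfies $\overline{JP}=W$. By $(*)$ it is nilpotent, so $J\ne\Sigma$. There is an element $x\in\Sigma\setminus J$ with $xJ\subset J$. Otherwise we could build arbitrarily long products $xs_1\cdots s_n\notin J$ with $s_i\in J$, whereas such a product maps $P$ into $O\subset W$ for large $n$.

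For this $x$ we have $xW\subset\overline{xJP}\subset W$. Hence the semigroup $I$ generated by $J$ and $x$ preserves $W$, and is nilpotent by $(*)$. But $xP\not\subset W$, so $\overline{IP}\supsetneq W$. This contradicts the maximality of $W$, and completes the proof of the lemma and of Theorem~D.

\section{Zero entropy groups}\label{sec:zero}

We first improve the bound on $\deg_1$ in the presence of an invariant class.

\begin{prop}\label{prop:invariant}
Let $S$ be as in Theorem~A. Assume that a nef class $H\in\cN$ is fixed by $s^*$ for all $s\in S$, and that $H^\nu\cdot L^{d-\nu}>0$ for some $1\le\nu\le d$. Then $\deg_1(g)\lesssim n^{2(d-\nu)}$ for $g\in S^n$.
\end{prop}

\begin{proof}
By (P2), $H$ is dominated by a multiple of $L$, so $H^j\cdot L^{d-j}>0$ for all $j\le\nu$. Set $u_j:=g^*L\cdot H^j\cdot L^{d-j-1}$. Theorem~\ref{thm:weighted}, with $\Theta=H^{\nu-1}$, $e=d-\nu+1$ and $k=1$, gives $u_{\nu-1}\lesssim n^{2(d-\nu)}$. For $1\le j\le\nu-1$, apply~\eqref{eq:two} with $x=g^*L$, $y=L$, $M=H$ and $\Omega=H^{j-1}\cdot L^{d-j-1}$. This yields $u_{j-1}\lesssim u_j$. Finally $u_0=\deg_1(g)$.
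\end{proof}

\begin{proof}[Proof of Corollary B]
By Yomdin's theorem~\cite{Y}, the eigenvalues of $g\in G$ on $H^2(X,\R)$ have modulus at most $1$. Hence $\lambda_1(g)=1$, and by Kronecker's theorem these eigenvalues are roots of unity. The elements of $G$ that act trivially modulo $3$ on the lattice $H^2(X,\Z)/\mathrm{torsion}$ form a finite index subgroup. If $\zeta$ is an eigenvalue of such an element, then $(\zeta-1)/3$ is an algebraic integer whose conjugates all have modulus less than $1$. So $\zeta=1$, and this subgroup acts unipotently.

Now let $G_0\subset G$ be any subgroup whose image $U\subset\GL(H^2(X,\R))$ is unipotent. By Kolchin's theorem $U$ is nilpotent, say of class $c$, and we may assume that $c\ge1$. Choose $u_1,\dots,u_c\in U$ with
$$
z:=[u_1,[u_2,\dots,[u_{c-1},u_c]\dots]]\ne1,
$$
where $z=u_1$ if $c=1$. Write $u_i=g_i^*$ with $g_i\in G_0$, and set $S:=\{g_1^{\pm1},\dots,g_c^{\pm1}\}$. In a nilpotent group of class $c$, the $c$-fold commutator is a homomorphism in each variable. Replacing each $u_i$ by $u_i^n$, we see that $z^{n^c}=w_n^*$ for a word $w_n$ in $S$ of length $O(n)$.

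The map $z$ does not fix $L$. Indeed, by Fujiki and Lieberman~\cite{Fu,Li}, an automorphism fixing a K\"ahler class has a power in the identity component of $\Aut(X)$. It thus has finite order on cohomology, whereas $z$ is unipotent and non-trivial. Hence $m\mapsto z^mL$ is a non-constant polynomial map from $\Z$ to the K\"ahler cone. K\"ahler classes of bounded mass form a bounded set, so the polynomial
$$
p(m):=z^mL\cdot L^{d-1}
$$
is non-constant. As it is positive on all of $\Z$, its degree is at least $2$. By Theorem~A,
$$
n^{2c}\lesssim p(n^c)=\deg_1(w_n)\lesssim n^{2(d-1)},
$$
and so $c\le d-1$.

If $\kappa:=\kappa(X)\ge1$, choose a pluricanonical map $\phi:X\dashrightarrow\mathbb P^N$ whose image has dimension $\kappa$. It is equivariant for a linear action of $\Aut(X)$ on $\mathbb P^N$. The pullback of the hyperplane class to a resolution of $\phi$ is thus an invariant nef class $H\in\cN$, and $H^\kappa\cdot L^{d-\kappa}>0$. Using Proposition~\ref{prop:invariant} in place of Theorem~A, we get $c\le d-\kappa$.
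\end{proof}

\begin{proof}[Proof of Corollary C]
For an automorphism, $\lambda_1$ is the spectral radius on $N^1(X)_\R$. We repeat the proof of the bound $c\le d-1$ with the lattice $N^1(X)$ and the ample cone. The theorem of Fujiki and Lieberman is not needed: the ample cone is open and $z\ne1$, so we may choose $L$ with $zL\ne L$.
\end{proof}

\begin{eg}\label{eg:sharp}
Let $E$ be a complex elliptic curve, and let $U_d$ be the group of upper unitriangular integer $d\times d$ matrices. It has nilpotency class $d-1$, and acts on $E^d$ with zero entropy, faithfully on $H^2$, cf.~\cite{DLOZ}. If $f$ is given by a single Jordan block $A$, then
$$
\deg_k(f^n)\asymp\|\wedge^kA^n\|^2\asymp n^{2k(d-k)}.
$$
So Theorem~A and the bound $d-1$ in Corollaries~B and~C are optimal.

For $1\le\kappa<d$, let $Y$ be a product of $\kappa$ curves of genus at least $2$, admitting a surjection $\pi:Y\to E$. Then $X=E^{d-\kappa}\times Y$ has Kodaira dimension $\kappa$. The group $U_{d-\kappa+1}$ acts on $X$, fixing $y\in Y$ and transforming the vector $(x_1,\dots,x_{d-\kappa},\pi(y))$ linearly. This action attains the bound $d-\kappa$ of Corollary~B.
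\end{eg}

\end{document}
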